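\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\tD}{\widetilde{D}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[Torus actions on monotone toric manifolds]{Hamiltonian torus actions and quantum cohomology for monotone toric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every Hamiltonian torus action on a monotone symplectic toric manifold has the same equivariant cohomology ring, equivariant Chern classes, isotropy weights and Duistermaat--Heckman measure as an action through the toric torus. No assumption is made on the dimension or on the fixed set. The proof identifies the equivariant quantum cohomology of the action with the Jacobian ring of an equivariant Hori--Vafa superpotential.
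\end{abstract}

\maketitle

\section{Introduction}

Algebraic torus actions on a toric Fano manifold are completely understood. Maximal tori of the automorphism group are conjugate, so every such action can be read off from the fan. Symplectic torus actions are a priori much more flexible, since they need not preserve any complex structure. In this paper we show that, for the monotone symplectic form, the two kinds of actions have the same fixed point data and the same equivariant cohomology. The link between them is closed-string mirror symmetry.

\subsection{The linearization problem}

Let $(X,\omega)$ be a closed symplectic toric manifold of dimension $2n>0$ with torus $T$. Assume that it is \emph{monotone}, which we normalize to mean $[\omega]=c_1(X)$. Let a compact torus $G$ act symplectically on $X$, with no assumed relation to $T$. Since $X$ is simply connected, the action is Hamiltonian. For a homomorphism $\rho:G\to T$, write $X^\rho$ for the manifold $X$ with $G$ acting through $\rho$. These are the \emph{linear} actions.

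One would like to know how far an arbitrary action can be from a linear one. For $\dim G=n$ this is a question of McDuff on toric structures \cite[Question 1.11]{McD}. She also points out that the Hamiltonian group might contain maximal tori of smaller dimension \cite[Remark 1.3(v)]{McD}. Our concern is with these smaller tori, and above all with circles, whose actions are not determined by a moment polytope. The basic question is the toric counterpart of the one studied for projective space by Petrie \cite{Pet} and, in the symplectic category, by Tolman \cite{Tol}.

\begin{question}\label{question}
Does every Hamiltonian $G$-action on $X$ have the equivariant cohomology, Chern classes and isotropy weights of some $X^\rho$?
\end{question}

The earlier results known to us restrict the dimension or the action. Karshon \cite{Kar} classified Hamiltonian circle actions in dimension four, and Cho \cite{Cho} studied monotone semifree actions in dimension six. Charton, Sabatini and Sepe \cite{CSS} showed that monotone tall actions of complexity one extend to toric actions. For $\PP^n$, Hattori \cite{Hat} determined the weights when the fixed points are isolated, and further results on actions with minimal fixed sets are in \cite{Tol,LT,JT}. Recent work on monotone manifolds \cite{KSZ,Hol} assumes that the action is of GKM type.

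We answer Question \ref{question} with no such assumption.

\begin{theorem}[Proved in Section \ref{sec:main}]\label{thm:main}
Let a torus $G$ act symplectically on a monotone toric manifold $(X,\omega)$. Then there are a homomorphism $\rho:G\to T$, whose kernel is that of the action, and an isomorphism of graded $H^*(BG;\Z)$-algebras
$$\Phi:H^*_G(X^\rho;\Z)\longrightarrow H^*_G(X;\Z)$$
which induces the identity on $H^*(X;\Z)$ and has the following properties.
\begin{enumerate}
\item $\Phi$ preserves the equivariant Chern classes of the tangent bundle.
\item $\Phi$ induces a bijection $F'\mapsto F$ between the fixed components of $X^\rho$ and of $X$, and graded ring isomorphisms $H^*(F';\Z)\cong H^*(F;\Z)$. Corresponding components have the same isotropy weights. Their tangent bundles, and the weight summands of their normal bundles, have the same Chern classes.
\item After a translation, the two moment maps take the same values on corresponding components and have the same Duistermaat--Heckman measure.
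\end{enumerate}
\end{theorem}

Monotonicity cannot be dropped, even when $X$ is Fano (Section \ref{sec:examples}). We do not prove that the action is conjugate to $X^\rho$ by a symplectomorphism, and that stronger question remains open.

\subsection{Unfoldings of quantum cohomology}

The strategy is taken from Chan, Lau, Leung and Tseng \cite{CLLT}. They compute unknown disk counts by comparing two superpotentials. Both have the quantum cohomology of $X$ as Jacobian ring, this ring is generically semisimple, and a universal unfolding then forces the two to coincide.

Here the unknown object is the equivariant quantum cohomology $QH_G^*(X)$. It is an unfolding of $QH^*(X)$, parametrized by the Lie algebra of $G$. Givental's equivariant version of the Hori--Vafa superpotential provides a second unfolding, parametrized by the Lie algebra of $T$. We show that the second is universal among unfoldings which satisfy a Lagrangian condition (Theorem \ref{thm:unfolding}), and that shift operators impose this condition on the first. Writing $D_1,\dots,D_m$ for the classes of the toric divisors, we obtain the following.

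\begin{theorem}[Proved in Section \ref{sec:main}]\label{thm:quantum}
In the setting of Theorem \ref{thm:main}, the classes $D_i$ have lifts $\tD_i\in H^2_G(X;\Z)$ which are invertible in $QH^*_G(X)$ and satisfy
\begin{equation}\label{eq:eqbat}
q^d=\prod_{i=1}^m\tD_i^{\,D_i\cdot d}\qquad\text{for all } d\in H_2(X;\Z).
\end{equation}
They are unique up to permuting indices with equal $D_i$. Moreover
$$QH_G^*(X)=\big(\operatorname{Sym}H^2_G(X;\C)\big)[\tD_1^{-1},\dots,\tD_m^{-1}].$$
\end{theorem}

Semisimplicity shows that the spectrum of $QH^*_G(X)$ is locally a graph over $H_2^G(X;\C)$. The main step is to prove that it is a graph globally, which we do by a residue computation. A Lagrangian graph of this kind has the product form \eqref{eq:eqbat}, as in Kapranov's Horn uniformization \cite{Kap}. The classical limit of \eqref{eq:eqbat} produces $\rho$ and $\Phi$. Finally we compare the weights using isotropy submanifolds and the first Pontryagin class, in the spirit of the divisibility arguments of \cite{Pet,Hat,Tol}.

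\subsection{Outline}

Section \ref{sec:review} collects the results that we quote. Section \ref{sec:unfold} is purely algebraic and proves the universality statement. Section \ref{sec:comparison} proves the two theorems above, and deduces that the Duistermaat--Heckman function is log-concave and that the action is equivariantly bordant to a linear one. Section \ref{sec:nonabelian} determines which monotone toric manifolds have non-abelian compact connected groups of symplectomorphisms.

\section{Toric manifolds and their equivariant quantum cohomology}\label{sec:review}

\subsection{Toric Fano manifolds}\label{sec:toric}

We refer to \cite{CLS} for this subsection. The manifold $X$ is a smooth toric Fano variety. Let $v_1,\dots,v_m$ be the primitive generators of the rays of its fan, and put $l=m-n$. We call a subset $\tau\subset\{1,\dots,m\}$ a \emph{cone} if the corresponding rays span a cone of the fan. In that case $V(\tau)$ denotes the intersection of the corresponding toric divisors.

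Let $D_i^T\in H^2_T(X;\Z)$ be the equivariant class of the $i$-th toric divisor. Then
\begin{equation}\label{eq:SR}
H^*_T(X;\Z)=\Z[D_1^T,\dots,D_m^T]\Big/\Big(\prod_{i\in I}D_i^T: I\text{ is not a cone}\Big),
\end{equation}
and $c^T(X)=\prod_i(1+D_i^T)$. The group $H^*(X;\Z)$ is torsion free and is generated as a ring by the $D_i$.

If $\sigma$ is a maximal cone, then $\prod_{i\in\sigma}D_i$ is the point class and $\{D_i\}_{i\notin\sigma}$ is a basis of $H^2(X;\Z)$. Hence each $D_i$ is primitive. The class $d$ Poincar\'e dual to $c_1^{n-1}$ satisfies $D_i\cdot d>0$ for all $i$. In particular $D_i\ne-D_j$ for all $i,j$.

A minimal subset $I$ which is not a cone is called a primitive collection. By \cite{Bat91} it determines a class $d_I\in H_2(X;\Z)$ with $D_i\cdot d_I=1$ for $i\in I$ and $D_i\cdot d_I\le 0$ for $i\notin I$. Since $X$ is Fano, $c_1\cdot d_I>0$.

\subsection{The Landau--Ginzburg mirror}

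Choose a basis $p_1,\dots,p_l$ of $H^2(X;\Z)$. Write the group ring of $H_2(X;\Z)$ as $\C[q^{\pm1}]$, with $q^d=\prod_a q_a^{p_a\cdot d}$, and put $\TT=\Spec\C[q^{\pm1}]$. Each $D_i$ is an integral linear form in $p=(p_1,\dots,p_l)$.

\begin{theorem}[Batyrev's presentation \cite{Bat93,Giv,MT}]\label{thm:bat}
The small quantum cohomology ring $QH^*(X)=H^*(X;\C)\otimes\C[q^{\pm1}]$ is isomorphic to
$$R_0:=\C[p][D_1^{-1},\dots,D_m^{-1}].$$
The isomorphism is the identity on $H^2(X)$ and sends $q^d$ to $\prod_iD_i^{D_i\cdot d}$.
\end{theorem}

Equivalently, $R_0$ is the relative Jacobian ring of the Hori--Vafa superpotential $W=Z_1+\dots+Z_m$ on the fibers of the map $(\C^\times)^m\to\TT$ given by $q^d=\prod_i Z_i^{D_i\cdot d}$. Since $R_0$ is a domain, $QH^*(X)$ is semisimple for generic $q$.

\subsection{Hamiltonian torus actions}\label{sec:ham}

Let $k=\dim G\ge1$, and let $\lambda=(\lambda_1,\dots,\lambda_k)$ be a basis of $H^2(BG;\Z)$. Chern classes and weights refer to an invariant compatible almost complex structure. Since $H^*(X;\Z)$ is torsion free and even, $H^*_G(X;\Z)$ is a free $\Z[\lambda]$-module, and its quotient by $\lambda$ is $H^*(X;\Z)$. We denote the image of $u$ in $H^*(X)$ by $\bar u$.

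Restriction to the fixed set $X^G$ is injective on rational equivariant cohomology, and is bijective after tensoring with $\Q(\lambda)$ \cite{AB}. If $u$ has degree two and $F$ is a fixed component, we write
$$u|_F=\bar u|_F+u(F),\qquad u(F)\in H^2(BG).$$
When $u(F)\neq0$, the class $u|_F$ is not a zero divisor in $H^*(F;\Q)[\lambda]$.

For a circle action, the normal bundle of $F$ splits into weight bundles $N_w$. Let $N^\pm$ be the sum of those with $\pm w>0$. We choose the sign of the moment map $H$ so that $N^-=0$ at the minimum.

\begin{lemma}[\cite{AB,Kir}]\label{lem:morse}
Let $M$ be a closed connected Hamiltonian $S^1$-manifold, $F$ a fixed component, and $\eta\in H^*_{S^1}(M;\Q)$. If $\eta$ vanishes on all fixed components where $H<H(F)$, then $\eta|_F$ is divisible by the equivariant Euler class $e(N^-)$. If $N^-=0$, then $F$ is the set where $H$ attains its minimum. The analogous statements hold for $-H$ and $N^+$.
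\end{lemma}

\subsection{Shift operators}\label{sec:shift}

Put $B=\C[\lambda][q^{\pm1}]$. The equivariant quantum cohomology
$$QH^*_G(X)=H^*_G(X;\C)\otimes\C[q^{\pm1}]$$
is a commutative graded $B$-algebra, finite and free over $B$. In this grading we halve degrees, so that $\deg q^d=c_1\cdot d$ and $\deg\lambda_j=1$. The quotient by $\lambda$ is $QH^*(X)$. By monotonicity and Gromov compactness, the product is a finite sum
\begin{equation}\label{eq:product}
u\star u'=u\cup u'+\sum_{c_1\cdot d>0}q^d\,(u\star u')_d .
\end{equation}

Choose a fixed point $x_0$, and lift each $p_a$ to the equivariant class which vanishes at $x_0$. This identifies $H^2_G(X;\Z)$ with the integral linear forms in $(p,\lambda)$. The quantum connection on $QH^*_G(X)[\hbar]$ consists of the commuting operators
$$\nabla_a=\hbar\, q_a\frac{\partial}{\partial q_a}+p_a\star .$$

\begin{theorem}[Shift operators \cite{LJ}]\label{thm:shift}
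For a Hamiltonian $G$-action on a closed monotone symplectic manifold, there are commuting invertible $\C[\hbar][q^{\pm1}]$-linear operators $\mathbb S_1,\dots,\mathbb S_k$ on $QH^*_G(X)[\hbar]$ such that
$$\mathbb S_j\lambda_i=(\lambda_i-\delta_{ij}\hbar)\,\mathbb S_j,\qquad \mathbb S_j\nabla_a=\nabla_a\mathbb S_j .$$
\end{theorem}

These operators are attached to a basis of cocharacters of $G$, and they lift the Seidel representation \cite{Sei}. They count holomorphic sections of Hamiltonian fibrations over $\PP^1$, with the exponent of $q$ measured from the section given by $x_0$. The counts are finite sums, again by monotonicity. Other sign conventions amount to replacing $\mathbb S_j$ by its inverse or $\hbar$ by $-\hbar$.

Shift operators originate in algebraic geometry \cite{OP,Iri}. Theorem \ref{thm:shift} is the symplectic version due to Liebenschutz-Jones. See also \cite{GMP}, and \cite[\S3.4]{Cai} for general closed Hamiltonian manifolds.

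\section{Lagrangian unfoldings of the Jacobian ring}\label{sec:unfold}

Introduce variables $S_1,\dots,S_k$, and abbreviate $u=(p,\lambda)$ and $y=(q,S)$. The ring $\C[u,y^{\pm1}]$ carries the Poisson bracket with $\{u_i,y_j\}=\delta_{ij}y_j$ and $\{u_i,u_j\}=\{y_i,y_j\}=0$. It comes from the symplectic form
$$\Omega=\sum_{i=1}^{l+k} du_i\wedge d\log y_i .$$

\begin{defn}[Lagrangian unfolding]\label{def:unfolding}
A Lagrangian unfolding of $R_0$ is a commutative graded $B$-algebra $R$, finite and free over $B$, together with $B$-algebra generators $p_1,\dots,p_l$ of degree one and units $S_1,\dots,S_k$, such that
\begin{enumerate}
\item[(a)] $R/\lambda R\cong R_0$, compatibly with $p$ and $q$;
\item[(b)] the kernel $\mathcal I$ of $\C[u,y^{\pm1}]\to R$ satisfies $\{\mathcal I,\mathcal I\}\subset\mathcal I$.
\end{enumerate}
\end{defn}

Put $P=\Spec\C[p,\lambda]$ and $P_0=\{\lambda=0\}\subset P$. For a linear form $w$ on $P$, let $\bar w$ be its restriction to $P_0$. The following theorem is the counterpart of the universal unfolding used in \cite{CLLT}.

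\begin{theorem}\label{thm:unfolding}
Let $R$ be a Lagrangian unfolding of $R_0$. Then there are linear forms $\tD_1,\dots,\tD_m$ on $P$ with rational coefficients, restricting to $D_1,\dots,D_m$ on $P_0$, such that
$$R=\C[p,\lambda][\tD_1^{-1},\dots,\tD_m^{-1}],\qquad q^d=\prod_i\tD_i^{\,D_i\cdot d}.$$
They are unique up to permuting indices with equal $D_i$.
\end{theorem}

We begin by comparing $\Spec R$ with $P$ near the generic point of $P_0$.

\begin{lemma}\label{lem:local}
The ring $R$ is a domain and $\mathfrak n=\lambda R$ is a prime ideal. The homomorphism of local rings
$$\mathcal O:=\C[p,\lambda]_{(\lambda)}\longrightarrow\mathcal O':=R_{\mathfrak n}$$
induces an isomorphism of associated graded rings. The fraction field $K$ of $R$ is a finite extension of $\C(p,\lambda)$.
\end{lemma}

\begin{proof}
The quotient $R/\mathfrak n=R_0$ is a domain, finite and free over $B/\lambda B$. So $\mathfrak n$ is prime, and it is the only prime of $R$ lying over $\lambda B$. Since $R$ is free over the domain $B$, each associated prime of $R$ contracts to zero in $B$. By going-up it is contained in $\mathfrak n$. Hence $R\to\mathcal O'$ is injective.

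The ring $\mathcal O'$ is finite and free over $B_{\lambda B}$, so it has dimension $k$. Its maximal ideal is generated by $\lambda_1,\dots,\lambda_k$. Thus $\mathcal O'$ is regular, and $R$ is a domain.

Both $\mathcal O$ and $\mathcal O'$ are regular, with parameters $\lambda$ and residue field $\C(p)$. Their associated graded rings are therefore both $\C(p)[\lambda]$. In particular $\mathcal O\to\mathcal O'$ is injective. Finally, $K$ is a finitely generated field of transcendence degree $l+k$.
\end{proof}

\begin{lemma}\label{lem:residue}
Let $Z$ be a prime divisor on a normal variety with function field $K$, and suppose that $p$ and $\lambda$ are regular at the generic point of $Z$. Then the linear form
$$w_Z=\sum_a\ord_Z(q_a)\,p_a+\sum_j\ord_Z(S_j)\,\lambda_j$$
is constant on $Z$.
\end{lemma}

\begin{proof}
The prime ideal $\mathcal I$ defines a subvariety of half the ambient dimension. By (b) it is coisotropic at its smooth points, and hence Lagrangian. So $\Omega$ vanishes as a rational two-form on our variety.

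Near a general point of $Z$, take a local equation $t$ of $Z$ and write $y_i=t^{\ord_Z(y_i)}y_i'$ with $y_i'$ invertible. Then
$$0=\Omega=dw_Z\wedge\frac{dt}{t}+\sum_i du_i\wedge d\log y_i' .$$
The last sum is regular. Taking the residue along $Z$ gives $d(w_Z|_Z)=0$.
\end{proof}

The next statement is the key point.

\begin{prop}\label{prop:birational}
We have $K=\C(p,\lambda)$.
\end{prop}

\begin{proof}
Let $\nu$ be the valuation of $\C(p,\lambda)$ given by the order of vanishing along $P_0$. It corresponds to the exceptional divisor of the blow-up of $P$ along $P_0$. Let $v$ be any extension of $\nu$ to $K$. Then $v$ is a multiple of $\ord_Z$, where $Z$ is a prime divisor on the normalization of this blow-up in $K$.

The divisor $Z$ dominates $P_0$, and $\lambda$ vanishes on it. By Lemma \ref{lem:residue}, the linear form $\bar w_Z$ is constant on $P_0$, and so it is zero. This says that $v(q_a)=0$ for all $a$.

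It follows that the valuation ring of $v$ contains $B$. It then contains $R$, which is integral over $B$. The center of $v$ in $R$ contains $\mathfrak n$ and meets $\C[p]$ trivially. Since $R/\mathfrak n$ is a localization of $\C[p]$, the center equals $\mathfrak n$. Thus $v\ge0$ on $\mathcal O'$, and $v\ge j$ on $\mathfrak n^j\mathcal O'$.

Let $f\in\mathcal O'$ have $\mathfrak n$-adic order $j$. By Lemma \ref{lem:local} there is $g\in\mathcal O$ with $\nu(g)=j$ and $f-g\in\mathfrak n^{j+1}\mathcal O'$. Hence $v(f)=j$, and $v$ is the $\mathfrak n$-adic valuation.

So $\nu$ has exactly one extension to $K$. By Lemma \ref{lem:local}, this extension has the same value group and residue field as $\nu$. The formula $[K:\C(p,\lambda)]=\sum_v e_vf_v$ for separable extensions completes the proof.
\end{proof}

Each $q^d$ is now a rational function on $P$. It is homogeneous, because $R$ is graded. Let $Z\subset P$ be a prime divisor along which some $q^d$ has a zero or a pole. Then $Z$ is a cone, and $\ord_Z(q^d)=\bar w_Z\cdot d$, so that $\bar w_Z\neq0$. By Lemma \ref{lem:residue}, $Z$ is the hyperplane $w_Z=0$. Comparing divisors on $P$, we obtain
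\begin{equation}\label{eq:horn}
q^d=c_d\prod_j w_j^{\,\bar w_j\cdot d}.
\end{equation}
Here $c_d\in\C^\times$, and the $w_j$ are finitely many pairwise non-proportional integral linear forms with $\bar w_j\ne0$.

Put $Y=\Spec R$. It is a closed subvariety of $P\times\TT$, birational to $P$. Hence it contains the graph of \eqref{eq:horn} over the complement of the hyperplanes $w_j=0$. By (a), $Y$ has at most one point over each point of $P_0$. This prevents factors of \eqref{eq:horn} from cancelling at $\lambda=0$.

\begin{lemma}\label{lem:sign}
Let $\delta\in H^2(X;\Z)$ be primitive, and let $J$ be the set of indices $j$ such that $\bar w_j=\mu_j\delta$ for some integer $\mu_j$. Then the $\mu_j$ with $j\in J$ all have the same sign.
\end{lemma}

\begin{proof}
For $j\in J$ write $w_j=\mu_j(\delta-\chi_j)$, where the $\chi_j$ are distinct linear forms in $\lambda$. Choose $\lambda^0$ so that the numbers $b_j=\chi_j(\lambda^0)$ are distinct. Choose $p^0\in P_0$ with $\delta(p^0)=0$ and $\bar w_j(p^0)\ne0$ for $j\notin J$, and choose $e\in P_0$ with $\delta(e)=1$. At the point $(p^0+se,\,t\lambda^0)\in P$, formula \eqref{eq:horn} reads
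$$q^d=h_d(s,t)\,f(s,t)^{\delta\cdot d},\qquad f(s,t)=\prod_{j\in J}(s-b_jt)^{\mu_j},$$
where $h_d$ is regular and nonzero at the origin.

Suppose that both signs occur. Then $f=f_+/f_-$, where $f_\pm$ are coprime products of the linear factors and both vanish at the origin. For each $c\in\C^\times$, the plane curve $f_+=cf_-$ passes through the origin and meets the lines $s=b_jt$ nowhere else. We let $(s,t)$ tend to the origin along this curve. Since $Y$ is closed, it contains the point over $p^0$ with $q^d=h_d(0,0)\,c^{\delta\cdot d}$. As $c$ varies we get infinitely many points of $Y$ over $p^0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unfolding}]
Restricting \eqref{eq:horn} to $P_0$ and using (a) gives
$$c_d\prod_j\bar w_j^{\,\bar w_j\cdot d}=\prod_iD_i^{\,D_i\cdot d}.$$
Comparing orders along $\delta=0$, we find
$$\sum_{j\in J}\mu_j\,\delta=\sum_{i:\,D_i=\pm\delta}D_i .$$
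There is no cancellation on the left, by Lemma \ref{lem:sign}, and none on the right, by Section \ref{sec:toric}. So $J$ is nonempty exactly when $\pm\delta$ is one of the $D_i$. If $\delta=D_i$, then the $\mu_j$ are positive and their sum is the number of indices $i'$ with $D_{i'}=\delta$.

For these indices let $\tD_{i'}$ run through the forms $w_j/\mu_j$ with $j\in J$, each repeated $\mu_j$ times. Then $q^d$ is a constant multiple of $\prod_i\tD_i^{D_i\cdot d}$. Restriction to $P_0$ shows that the constant is $1$.

Taking $d$ with all $D_i\cdot d>0$, we see that each $\tD_i$ is a unit of $R$. Since $R$ is generated by $p$, $\lambda$ and the $q^d$, it is the stated localization. Two lifts of toric divisor classes are proportional only if they are equal, so uniqueness follows from unique factorization in $\C[p,\lambda]$.
\end{proof}

\section{Comparison between an arbitrary action and the toric action}\label{sec:comparison}

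\subsection{The main theorem}\label{sec:main}

We first check that Section \ref{sec:unfold} applies. That quantum cohomology defines a Lagrangian variety goes back to Givental and Kim \cite{GK}. The version involving Seidel elements is due to Teleman \cite{Tel} and Gonz\'alez, Mak and Pomerleano \cite{GMP}. We include the short argument in the form that we need.

\begin{prop}\label{prop:isunfolding}
The ring $R=QH^*_G(X)$ is a Lagrangian unfolding of $R_0$.
\end{prop}

\begin{proof}
The $\C[\lambda]$-algebra $H^*_G(X;\C)$ is generated by the $p_a$. By \eqref{eq:product} and induction on the degree, the $p_a$ generate $R$ over $B$. Condition (a) is Theorem \ref{thm:bat}. Modulo $\hbar$, the operator $\mathbb S_j$ is invertible, $B$-linear, and commutes with each $p_a\star$. It is therefore multiplication by a unit $S_j\in R$.

Let $\mathcal A$ be the $\C[\hbar]$-algebra generated by commuting elements $u_i$ and commuting invertible elements $y_i$, with $[u_i,y_j]=\hbar\delta_{ij}y_j$. By Theorem \ref{thm:shift} it acts on $R[\hbar]$, with $p_a$ acting as $\nabla_a$ and $S_j$ as $\mathbb S_j$. Modulo $\hbar$ this is the multiplication action of $\C[u,y^{\pm1}]$ on $R$.

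Let $f,g\in\mathcal I$, with lifts $\hat f,\hat g\in\mathcal A$. Both lifts map $R[\hbar]$ into $\hbar R[\hbar]$, so $[\hat f,\hat g]$ maps it into $\hbar^2R[\hbar]$. But $[\hat f,\hat g]$ is $\hbar$ times a lift of $\{f,g\}$. Hence $\{f,g\}$ acts on $R$ as zero, which is (b).
\end{proof}

Theorem \ref{thm:unfolding} now gives lifts $\tD_i\in H^2_G(X;\Q)$. The next lemma shows that they are integral, and so completes the proof of Theorem \ref{thm:quantum}.

\begin{lemma}\label{lem:integral}
The classes $\tD_i$ are integral, and for the cup product
\begin{equation}\label{eq:SRG}
\prod_{i\in I}\tD_i=0\qquad\text{whenever $I$ is not a cone.}
\end{equation}
\end{lemma}

\begin{proof}
For a primitive collection $I$, we have the identity of quantum products
$$\prod_{i\in I}\tD_i=q^{d_I}\prod_{i\notin I}\tD_i^{-D_i\cdot d_I}.$$
All exponents on the right are nonnegative and $c_1\cdot d_I>0$. By \eqref{eq:product}, comparing the coefficients of $q^0$ gives \eqref{eq:SRG}.

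Given $i$, choose a maximal cone $\sigma$ not containing it. The class $\prod_{j\in\sigma}\tD_j$ is nonzero, since it lifts the point class, and it is killed by $\tD_i$. By Section \ref{sec:ham}, $\tD_i(F)=0$ for some fixed component $F$. Thus $\tD_i$ is the unique lift of $D_i$ which vanishes at a point of $F$, and this lift is integral.
\end{proof}

The rest of the proof of Theorem \ref{thm:main} is topological. It uses only that the $\tD_i$ are integral lifts of the $D_i$ satisfying \eqref{eq:SRG}.

The map $H^2_T(X;\Z)\to H^2_G(X;\Z)$ which sends $D_i^T$ to $\tD_i$ commutes with the projections to $H^2(X;\Z)$. So it restricts to a map $H^2(BT;\Z)\to H^2(BG;\Z)$ between their kernels, which defines a homomorphism $\rho:G\to T$. By \eqref{eq:SR} and \eqref{eq:SRG} we obtain a homomorphism of $\Z[\lambda]$-algebras
$$\Phi:H^*_G(X^\rho;\Z)=H^*_T(X;\Z)\otimes_{H^*(BT;\Z)}\Z[\lambda]\longrightarrow H^*_G(X;\Z).$$
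Both sides are finite free graded modules and $\Phi$ is the identity modulo $\lambda$. Hence $\Phi$ is an isomorphism. It commutes with integration over $X$, as one sees on a homogeneous basis, whose elements have degree at most $2n$.

\begin{lemma}\label{lem:components}
There are a bijection $F'\mapsto F$ between the fixed components of $X^\rho$ and of $X$, and graded ring isomorphisms $\Psi_F:H^*(F';\Q)\to H^*(F;\Q)$, such that $\Phi(\eta)|_F=\Psi_F(\eta|_{F'})$ for all $\eta$. Here $\Psi_F$ is extended linearly over $\Q[\lambda]$. Statement (3) of Theorem \ref{thm:main} holds.
\end{lemma}

\begin{proof}
By localization, $H^*_G(X;\Q)\otimes\Q(\lambda)$ is the product of the local Artinian algebras $H^*(F;\Q)\otimes\Q(\lambda)$, and likewise for $X^\rho$. So $\Phi$ matches the factors.

For $u$ of degree two, $u(F')$ and $\bar u|_{F'}$ are the scalar and nilpotent parts of $u|_{F'}$. They are therefore sent to $\Phi(u)(F)$ and $\bar u|_F$. The classes $\bar u|_{F'}$ and $\bar u|_F$ generate $H^*(F';\Q)$ and $H^*(F;\Q)$, because the equivariant rings are generated in degree two. This gives the graded isomorphism $\Psi_F$.

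The equivariant symplectic classes of the two actions both lift $[\omega]$. After translating one moment map, they correspond under $\Phi$. Their restrictions to fixed points give the values of the moment maps. The integrals of their exponentials are the Fourier--Laplace transforms of the Duistermaat--Heckman measures. This proves (3).
\end{proof}

To compare Chern classes, we introduce
$$\Theta=\sum_{i=1}^m e^{\tD_i}-l-\ch^G(TX)\in\prod_jH^{2j}_G(X;\Q).$$
The first two terms are the image under $\Phi$ of the equivariant Chern character of $X^\rho$. The two actions have the same underlying symplectic manifold, so $\bar\Theta=0$. We shall prove that $\Theta=0$.

Assume for now that $G=S^1$, and regard $u(F)$ as a number. Let $F$ be a fixed component, and let $a$ run through its nonzero weights, with multiplicity. The corresponding component of $X^\rho$ is $F'=V(\tau)$ for a cone $\tau$. Its nonzero weights are the numbers $b_i=\tD_i(F)$ with $i\in\tau$, while $\tD_i(F)=0$ for $i\notin\tau$. For each integer $r\ge1$ put
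$$N^\pm_r=\bigoplus_{\pm w>0,\ r\mid w}N_w,\qquad
\tau_r^\pm=\{i\in\tau:\pm b_i>0,\ r\mid b_i\},\qquad
\eta^\pm_r=\prod_{i\in\tau^\pm_r}\tD_i,$$
and define
$$\gamma^\pm_r(F)=|\tau^\pm_r|-\operatorname{rank}N^\pm_r .$$
The weights at $F$ and $F'$ agree if and only if all $\gamma^\pm_r(F)$ vanish.

\begin{lemma}\label{lem:divide}
The class $\eta^\pm_r|_F$ is a nonzero multiple of $e(N^\pm_r)$ in $H^*(F;\Q)[\lambda]$. Consequently $\gamma_r^\pm(F)\ge0$ for all $r$, and $\gamma_1^\pm(F)=0$.
\end{lemma}

\begin{proof}
We treat the negative sign, the other being symmetric. The class $\Phi^{-1}(\eta_1^-)$ is dual to the submanifold $V(\tau_1^-)$ of $X^\rho$. Inside this submanifold all normal weights of $F'$ are positive, so $F'$ is its minimum. By Lemma \ref{lem:components}, $\eta^-_1$ vanishes on every fixed component $F_1$ of $X$ with $H(F_1)<H(F)$.

Let $M$ be the component of the fixed set of $\Z/r\subset S^1$ which contains $F$, and suppose that such an $F_1$ lies in $M$. Restrict the integral class $\tD_i$ to $M\times B(\Z/r)$. Since $M$ is connected, we get $\tD_i(F_1)\equiv\tD_i(F)$ modulo $r$. So for $i\in\tau_1^-\setminus\tau_r^-$ we have $\tD_i(F_1)\ne0$, and $\tD_i|_{F_1}$ is not a zero divisor. Cancelling these factors from $\eta_1^-|_{F_1}=0$ gives $\eta^-_r|_{F_1}=0$.

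The negative normal bundle of $F$ in $M$ is $N_r^-$. Lemma \ref{lem:morse}, applied to $M$, now gives the divisibility. The class $\eta^-_r|_F$ is nonzero because the $b_i$ are nonzero, and comparing degrees gives $\gamma^-_r(F)\geq0$. Finally $\gamma_1^+(F)+\gamma_1^-(F)=0$, because $\dim F=\dim F'$.
\end{proof}

We use the following identities for a positive integer $w$:
\begin{equation}\label{eq:arith}
\log w=\sum_{r\mid w}\Lambda(r),\qquad w=\sum_{r\mid w}J_1(r),\qquad w^2=\sum_{r\mid w}J_2(r).
\end{equation}
Here $\Lambda\ge0$ is the von Mangoldt function and $J_1,J_2>0$ are the Jordan totients.

\begin{lemma}\label{lem:product}
The product of the negative weights is the same at $F$ and at $F'$. Moreover $\int_F\prod_{j\in\sigma\setminus\tau}D_j=1$ for every maximal cone $\sigma\supset\tau$.
\end{lemma}

\begin{proof}
Let $C^\pm$ be the product of the weights of sign $\pm$ at $F'$ divided by the same product at $F$. Since $\gamma^\pm_1(F)=0$, the number $C^\pm$ is positive and $\eta_1^\pm|_F=C^\pm e(N^\pm)$. By \eqref{eq:arith},
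$$\log C^\pm=\sum_r\Lambda(r)\gamma^\pm_r(F)\ge0 .$$

The class $\eta_1^+\eta_1^-=\prod_{i\in\tau}\tD_i$ vanishes on all other fixed components, since it corresponds to the class dual to $F'$. It is therefore $C^+C^-$ times the equivariant class dual to $F$. Pass to ordinary cohomology, multiply by $\prod_{j\in\sigma\setminus\tau}D_j$, and integrate. This gives
$$1=C^+C^-\int_F\prod_{j\in\sigma\setminus\tau}D_j .$$
The integral is an integer and $C^\pm\ge1$, so all three factors equal $1$.
\end{proof}

\begin{lemma}\label{lem:agree}
If the weights at $F$ and $F'$ agree, then $\Theta|_F=0$.
\end{lemma}

\begin{proof}
The classes $\eta^\pm_r|_F$ and $e(N_r^\pm)$ have the same degree and the same restriction to a point. By Lemma \ref{lem:divide} they are equal. Their factors are not zero divisors, so descending induction on $|w|$ gives
$$e(N_w)=\prod_{i:\,b_i=w}(D_i|_F+w\lambda)$$
for every weight $w$. Expanding in $\lambda$ shows that $c(N_w)=\prod_{b_i=w}(1+D_i|_F)$ rationally. Hence the equivariant Chern character of the normal bundle of $F$ is $\sum_{i\in\tau}e^{\tD_i}|_F$, and
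$$\Theta|_F=\sum_{i\notin\tau}e^{D_i}|_F-l-\ch(TF).$$
This does not involve $\lambda$. So it equals $\bar\Theta|_F$, which is zero.
\end{proof}

\begin{prop}\label{prop:theta}
For every torus $G$ we have $\Theta=0$.
\end{prop}

\begin{proof}
First let $G=S^1$. Since $\bar\Theta=0$, the components of $\Theta$ in $H^2_G$ and $H^4_G$ have the form $c\lambda$ and $\frac12\lambda u$, with $c\in\Q$ and $u\in H^2_G(X;\Q)$. Put
$$\Delta^\pm(F)=\sum_rJ_1(r)\gamma^\pm_r(F)\ge0 .$$
Restricting to a point of $F$ and using \eqref{eq:arith}, we get
\begin{align}
c&=\sum b_i-\sum a=\Delta^+(F)-\Delta^-(F),\label{eq:c1}\\
u(F)&=\sum b_i^2-\sum a^2=\sum_rJ_2(r)\big(\gamma_r^+(F)+\gamma_r^-(F)\big).\label{eq:p1}
\end{align}
At the minimum of $H$ we have $\Delta^-=0$, and at the maximum $\Delta^+=0$. So \eqref{eq:c1} forces $c=0$.

Suppose that $F$ has at most one negative weight. By Lemmas \ref{lem:divide} and \ref{lem:product}, the negative weights at $F$ and $F'$ agree, so $\Delta^-(F)=0$. Then $\Delta^+(F)=0$ by \eqref{eq:c1}. Hence all the weights agree, and $u|_F=0$ by Lemma \ref{lem:agree}.

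If $u\neq0$, take a fixed component $F$ with $u|_F\neq0$ and $H(F)$ minimal. By Lemma \ref{lem:morse}, the degree two class $u|_F$ is divisible by $e(N^-)$. So $F$ has at most one negative weight, which contradicts the previous paragraph. Therefore $u=0$.

Now \eqref{eq:p1} shows that $\gamma_r^\pm(F)=0$ for all $r$ and all $F$. By Lemma \ref{lem:agree}, $\Theta$ vanishes on every fixed component, and so $\Theta=0$.

For general $G$, pull back the action along a cocharacter $S^1\to G$. The images of the $\tD_i$ are still integral lifts satisfying \eqref{eq:SRG}, so the image of $\Theta$ is zero. Expand a homogeneous component of $\Theta$ in a $\Q[\lambda]$-basis of $H^*_G(X;\Q)$. The coefficients are polynomials vanishing on all cocharacters, so they are zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have constructed $\rho$ and $\Phi$ and proved (3). Statement (1) follows from Proposition \ref{prop:theta}, since $H^*_G(X;\Z)$ is torsion free.

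Restrict $\Theta=0$ to a fixed component $F$. With $\chi$ running through the nonzero characters of $G$, we get
$$\ch(TF)+\sum_\chi e^\chi\ch(N_\chi)=\Psi_F\Big(\ch(TF')+\sum_\chi e^\chi\ch(N'_\chi)\Big).$$
Distinct exponentials are linearly independent, so (2) holds over $\Q$. The kernel of either action is the common kernel of its weights at one fixed component. Hence the kernels agree.

It remains to prove (2) over $\Z$. Choose a circle in $G$ which has the same fixed set as $G$ for both actions. For any prime $\ell$, a large cyclic $\ell$-subgroup of this circle again has the same fixed set. The Smith inequality \cite[Chapter III]{Bre} and localization give
$$\dim H^*(X^G;\mathbb F_\ell)\le\dim H^*(X;\mathbb F_\ell)=\dim H^*(X^G;\Q).$$
So $H^*(F;\Z)$ is torsion free.

The ring $H^*(F';\Z)$ is generated by the $D_i|_{F'}$, so $\Psi_F$ maps it into $H^*(F;\Z)$. By Lemma \ref{lem:product}, applied to the chosen circle, $\Psi_F$ preserves the point class and hence the Poincar\'e pairing. An isometric embedding between unimodular lattices of equal rank is surjective. This completes the proof.
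\end{proof}

\begin{remark}
The forms $Z_i=\tD_i$ identify $P$ with the space of pairs $(Z,\lambda)$ satisfying $\sum_iZ_iv_i=\rho_*\lambda$. For $Z\in(\C^\times)^m$ this is the fiberwise critical point equation of $W-\langle\rho_*\lambda,\log z\rangle$, where $z$ denotes the fiber coordinates. So Theorem \ref{thm:quantum} says that $QH_G^*(X)$ is the Jacobian ring of the equivariant superpotential of \cite{Giv}, pulled back along $\rho$.
\end{remark}

\subsection{Application to Duistermaat--Heckman measures and bordism}

The Duistermaat--Heckman function of a Hamiltonian torus action need not be log-concave, as an example of Karshon shows \cite{Kar2}. This cannot happen in our setting.

\begin{corollary}
The Duistermaat--Heckman function of any effective Hamiltonian torus action on a monotone toric manifold is log-concave.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}(3), the measure is the image of Lebesgue measure on the Delzant polytope under a linear projection. Its density is log-concave by the Brunn--Minkowski inequality.
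\end{proof}

\begin{corollary}
In the setting of Theorem \ref{thm:main}, $X$ and $X^\rho$ are equivariantly bordant as unitary $G$-manifolds.
\end{corollary}

\begin{proof}
The map $\Phi$ preserves equivariant Chern classes and integration, so the equivariant cohomology Chern numbers agree. By a theorem of L\"u and Wang \cite{LW}, these numbers determine the equivariant unitary bordism class when the group is a torus.
\end{proof}

\subsection{Examples}\label{sec:examples}

\subsubsection{Products of projective spaces}
Let a circle act symplectically on the monotone product $\PP^{n_1}\times\dots\times\PP^{n_s}$. By Theorem \ref{thm:main} there are integers $a_{ji}$, for $1\le j\le s$ and $0\le i\le n_j$, with the following properties. The fixed components are indexed by the tuples $(c_1,\dots,c_s)$ with $c_j\in\{a_{j0},\dots,a_{jn_j}\}$. The weights at such a component are the nonzero differences $a_{ji}-c_j$. Its integral cohomology ring is that of $\prod_j\PP^{m_j-1}$, where $m_j$ is the number of indices $i$ with $a_{ji}=c_j$.

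\subsubsection{The Hirzebruch surface $\mathbf F_2$}
Give $S^2\times S^2$ a product form with unequal areas, and let $T$ be the product torus. This manifold also carries the toric action of $\mathbf F_2$; see \cite[Remark 1.3(i)]{McD}. The isotropy weights of that action lie on three different lines, whereas those of any $X^\rho$ lie on at most two. So Theorem \ref{thm:main} fails for non-monotone forms on a toric Fano manifold.

The cohomology ring and Chern classes in this example are those of the monotone $S^2\times S^2$. Thus they do not suffice for Lemma \ref{lem:integral}.

\section{The relation with non-abelian symmetries}\label{sec:nonabelian}

For $\delta\in H^2(X;\Z)$, let $m_\delta$ be the number of indices $i$ with $D_i=\delta$. Let $\mathcal W_X$ be the product of the symmetric groups $\mathfrak S_{m_\delta}$. It is the Weyl group of the identity component of the algebraic automorphism group of $X$. Masuda \cite{Mas} described the compact groups of symplectomorphisms which contain $T$. The uniqueness in Theorem \ref{thm:quantum} gives information without this hypothesis.

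\begin{theorem}
Let a compact connected Lie group $L$ act effectively and symplectically on a monotone toric manifold $X$. Then the Weyl group of $L$ is isomorphic to a subgroup of $\mathcal W_X$. In particular, $X$ admits such an action with $L$ non-abelian if and only if two distinct toric divisors are homologous.
\end{theorem}

\begin{proof}
Let $G$ be a maximal torus of $L$. The Weyl group of $L$ acts on $QH^*_G(X)$ by ring automorphisms. Since $L$ is connected, it acts trivially on $H^*(X)$ and fixes each $q^d$. By the uniqueness in Theorem \ref{thm:quantum}, it permutes the classes $\tD_i$ lying over each $\delta$. There are at most $m_\delta$ of these.

The homomorphism $\rho$ is injective, so the $\tD_i$ span $H^2_G(X;\Z)$, which contains the character lattice of $G$. The Weyl group acts faithfully on this lattice. Hence it acts faithfully on the set of the $\tD_i$, and so it embeds in $\mathcal W_X$.

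If all $m_\delta\le1$, the Weyl group of $L$ is trivial and $L$ is a torus. Conversely, suppose that $D_i=D_j$ with $i\neq j$, and present $X$ as a symplectic quotient of $\C^m$. The standard action of $SU(2)$ on the $i$-th and $j$-th coordinates commutes with the torus by which we reduce. It descends to a nontrivial action on $X$.
\end{proof}

\end{document}
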